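\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Notation}{Notation}
\newtheorem{claim}{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\hh}{\widehat{h}}
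\newcommand{\dg}{\widehat{\deg}\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Heights of K-semistable Fano varieties]{An arithmetic Santal\'o inequality for K-semistable Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every metrized model of an $n$-dimensional K-semistable log Fano pair of degree $V$ over $\Qb$ has normalized height at most $\frac12\log((2\pi^2)^n n!/V)+C(d)$, where $d\le n$ is the complexity of a torus action. This bounds the Arakelov K-energy from below, with optimal dependence on $V$. The height inequality conjectured by Andreasson and Berman follows in all large dimensions for bounded complexity, and in each dimension outside a bounded family.
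\end{abstract}

\section{Introduction}

Besides detecting canonical metrics, K-stability is expected to govern the heights of varieties. Odaka \cite{Od} attached to each metrized model an \emph{Arakelov K-energy}, whose infimum generalizes the Faltings height. Hattori and Odaka \cite{HO} showed that models with suitably stable reductions attain this infimum. Our subject is how small it can be. For K-semistable Fano varieties over a function field of characteristic zero it is non-negative \cite{CP}. Over number fields, Andreasson and Berman predict that projective space is extremal.

\begin{Notation}[Arithmetic setup]\label{not.ar}
Let $F$ be a number field. Its absolute values $|\cdot|_v$ extend the standard ones of $\Q$ and have weights $n_v=[F_v:\Q_v]/[F:\Q]$. Let $(X,\Delta)$ be a geometrically irreducible projective klt pair of dimension $n$ over $F$, such that $L=-(K_X+\Delta)$ is an ample $\Q$-divisor. Put $V=(L^n)$.

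A \emph{metrized model} consists of a normal projective model $\cX$ over $\cO_F$, an effective extension $\mathcal D$ of $\Delta$, and a relatively ample extension $\cL$ of $L$ with continuous semipositive metrics. These metrics define measures $\mu_v$ on $X_v(\C)$, where $|dz|^2$ is Lebesgue measure. The divisor $\Theta=K_{\cX/\cO_F}+\mathcal D+\cL$ is vertical. Let $a_{\mathfrak p}$ be the largest number such that $\Theta\ge a_{\mathfrak p}\cX_{\mathfrak p}$ over $\mathfrak p$.
\end{Notation}

\begin{Def}[cf.\ \cite{AB1}]
The \emph{normalized height} of a metrized model is
\[
\hh(\cX,\overline\cL):=\frac{1}{[F:\Q]}\biggl\{\frac{(\overline\cL^{\,n+1})}{(n+1)V}-\sum_{\mathfrak p}a_{\mathfrak p}\log N\mathfrak p\biggr\}+\frac12\sum_{v\mid\infty}n_v\log\mu_v(X_v(\C)).
\]
\end{Def}

If $X$ is smooth and $\Delta=0$, the Arakelov K-energy of a smooth positive metric is
\[
h_K(\cX,\overline\cL)=\frac1{V[F:\Q]}\Bigl\{\frac n{n+1}(\overline\cL^{\,n+1})+(\overline\cL^{\,n}.\overline{K}_{\cX/\cO_F})\Bigr\},
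\]
where we metrize $K_X$ by the Monge--Amp\`ere measure of mass one. The ampleness of $\cL$ and Jensen's inequality give $h_K\ge-\hh$. So an upper bound for $\hh$ is a lower bound for $h_K$.

\begin{Conj}[Andreasson--Berman \cite{AB1,AB2}]\label{AB}
Suppose that $(X,\Delta)$ is K-semistable, $\Theta=0$, and every $\mu_v$ has mass one. Then
\[
\frac{(\overline\cL^{\,n+1})}{[F:\Q]}\le\frac{(n+1)^{n+1}}2\Bigl((n+1)\sum_{k=1}^n\frac1k-n+\log\frac{\pi^n}{n!}\Bigr).
\]
The right side is the value for $\PP^n_\Z$ with the Fubini--Study metric.
\end{Conj}

Andreasson and Berman treat canonical toric models, diagonal hypersurfaces, and certain hyperplane arrangements and orbifold curves. For canonical toric models they deduce $\hh\le\frac12\log((2\pi^2)^nn!/V)$ from the functional Santal\'o inequality. We show that, up to a constant, this holds for every K-semistable pair and every model.

\begin{Thm}[Main Theorem ($=$Theorem \ref{main})]
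There are constants $C(d)$, $d\ge0$, with the following property. If $(X,\Delta)$ is K-semistable and a torus of dimension $n-d$ acts faithfully on it over $\Qb$, then every metrized model satisfies
\[
\hh(\cX,\overline\cL)\le\frac12\log\frac{(2\pi^2)^n\,n!}{V}+C(d).
\]
\end{Thm}

The trivial torus is allowed, so the case $d=n$ covers all K-semistable pairs. Nothing is assumed about the reductions. The coefficient $\frac12$ of $\log(1/V)$ is optimal, by the lower bound in \cite{AB1} for toric varieties of arbitrarily small degree.

\begin{Cor}\label{cor}
\begin{enumerate}
\item For each $n$ there is $V_n>0$ such that Conjecture \ref{AB} holds whenever $V\le V_n$. For $\Delta=0$ it therefore holds outside a bounded family.
\item For each $d$ there is $n_0(d)$ such that Conjecture \ref{AB} holds if $\Delta=0$, $n\ge n_0(d)$, and a torus of dimension $n-d$ acts faithfully on $X_{\Qb}$.
\end{enumerate}
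\end{Cor}

We do not prove Conjecture \ref{AB} in full, nor do we treat its equality case. Our $C(d)$ is explicit only for $d\le2$, because it comes from Birkar's boundedness theorems \cite{Bi1,Bi2}. Part (2) also uses the volume gap theorems of the preprints \cite{LM} (smooth case) and \cite{OA} (singular case).

The proof degenerates the anticanonical series, step by step, to a semistable monomial series. When no semistable degeneration is available, we create one by adding sections that vanish at a point of nearly minimal height on a bounded variety. This costs a bounded amount at the infinite places and nothing at the finite places.

The use of a minimal point is modelled on Viehweg's trick for weak positivity, and the cutting down of centres on \cite{AS}. Refining linear series along valuations is the method of \cite{AZ}. The final step is that of \cite{AB1}, combined with Chebyshev transforms \cite{WN}.

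\section{Preliminaries}

This section has three parts. In \S\ref{Kst.sec} we set up a form of K-semistability that is preserved by degeneration without finite generation. In \S\ref{na.sec} we prove a substitute for $L^2$-extension at finite places. In \S\ref{norm.sec} we introduce norms and slopes. Degrees $k$ are always sufficiently divisible.

\subsection{K-stability of linear series}\label{Kst.sec}

\begin{Notation}[Geometric setup]
Let $K$ be a function field of dimension $d$ over $\Qb$, let $M$ be a lattice, and put $K[M]=\bigoplus_{a\in M}Kz^a$. The element $fz^a$ has \emph{weight} $a$, and $w(fz^a):=w(f)$ for a valuation $w$ of $K$. Fix a closed point $y$ of a variety $Y$ and a homomorphism $\cO_{Y,y}\to K$. Valuations are non-negative on $\cO_{Y,y}$ and models are projective over it. We say ``over $y$'' to stress this; outside this subsection, $Y$ is a point unless specified. We write $A_E$ for the log discrepancy on a model $E$.
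\end{Notation}

\subsubsection{Systems}
A \emph{series} $W$ is a sequence of non-zero $M$-graded subspaces $W_k\subset K[M]$ such that $W_kW_l\subset W_{k+l}$ and $W_k\subset\bigoplus_{|a|\le Ck}H^0(kD)z^a$, for a constant $C$ and a divisor $D$ on a projective variety. It is \emph{full} if every homogeneous element of $K[M]$ is a ratio of two homogeneous elements of some $W_k$.

Let $b(W)$ be the limit of the mean weight of $W_k$, divided by $k$. Let $S(W;w)$ be the corresponding limit of the mean value of $w$ on a $w$-adapted basis. These limits exist by the theory of Okounkov bodies \cite{KK,BC}, applied in the field generated by the ratios of $W$. The same theory approximates $W$ in volume by finitely generated subseries. On a klt model, Izumi's inequality gives $|w(s)|\le CkA_E(w)$ for $0\ne s\in W_k$.

\begin{Def}
A \emph{system} $\cW$ consists of a non-zero $\omega\in\Omega^d_K$, a weight $\kappa\in M$, and finitely many series $W^j$ with real coefficients $c_j\ge0$, such that
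\[
W^0\text{ is full},\qquad c_0>0,\qquad \textstyle\sum_jc_jb(W^j)=\kappa .
\]
We put $A(w)=A_E(w)+w(\dv\omega)$, $S(w)=\sum_jc_jS(W^j;w)$ and $\beta=A-S$.

A \emph{member} is an element $g\in K^\times\otimes\R$ with $gz^\kappa=\prod s_i^{e_i}$, where $s_i\in W^{j(i)}_{k_i}$ is homogeneous, $e_i\ge0$, and $\sum_{j(i)=j}e_ik_i=c_j$ for each $j$.
\end{Def}

For $g\in K^\times\otimes\R$ put $B_g=\dv g-\dv\omega$. Then $K_E+B_g\sim_\R0$, and the log discrepancy of this sub-pair is $A_g(w)=A(w)-w(g)$.

Given two valuations $w,w'$, there are members $g$ with $(w(g),w'(g))$ arbitrarily close to $(S(w),S(w'))$. Indeed, take the product of homogeneous bases of the $W^j_k$ adapted to both. After normalization its weight is $\kappa+o(1)$. Since $b(W^0)$ is interior to the body of weights of $W^0$, small powers of finitely many fixed elements correct the error. We call these members \emph{of basis type}.

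\begin{Def}
A system is \emph{semistable over $y$} if:
\begin{enumerate}
\item[(S1)] $\beta(w)\ge0$ for all quasi-monomial $w$;
\item[(S2)] on some $\Q$-factorial model $E$ we have $B_g\ge0$ for every member $g$, and $B_{g_0}$ is effective and klt for some $g_0\in K^\times\otimes\Q$.
\end{enumerate}
We then call $g\in K^\times\otimes\R$ \emph{effective} if $B_g\ge0$ on $E$.
\end{Def}

\begin{Ex}\label{ex.top}
Take $K=\Qb(X)$, $M=0$, and the single series $W^0_k=H^0(X,-k(\dv\omega+\Delta))$ with $c_0=1$. Then (S2) holds on a small $\Q$-factorialization, and (S1) is the valuative criterion for K-semistability \cite{BJ}.
\end{Ex}

A \emph{monomial valuation} $\nu$ is given by local coordinates $u_1,\dots,u_\rho$ cutting out a subvariety $\Sigma$ of a smooth model, and a monomial order. Quasi-monomial valuations and their compositions are of this form. We have $\gr_\nu K=K'[u^{\pm1}]$ with $K'=\Qb(\Sigma)$. Write the initial form of $\omega$ as $u^{\kappa_\nu}\omega'\wedge\dlog u$. Then $\gr_\nu\cW$ denotes the data
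\[
K',\quad M\oplus\Z^\rho,\quad\omega',\quad(\kappa,\kappa_\nu),\quad(\gr_\nu W^j,c_j).
\]
If $g$ has initial form $g'u^{\kappa_\nu}$, we call $g'$ its \emph{residue}. Every member of $\gr_\nu\cW$ is the residue of a member of $\cW$.

\subsubsection{Adjunction}

\begin{Lem}\label{slack}
Let $\cW$ satisfy {\rm(S1)}, and let $w$ be quasi-monomial with $\beta(w)=0$. Let $\cC$ be the set of members with $A_g(w)<0$, or of all members if $w$ is trivial. Let $D$ be a divisor on a smooth model $\tE$ with $w(D)\le0$. Then there is $c>0$ such that, for each $\epsilon>0$, some finite set $\cC_0\subset\cC$ satisfies
\[
\max_{g\in\cC_0}A_g(w')\ge c\,w'(D)-\epsilon A_{\tE}(w')\quad\text{for all divisorial }w'.
\]
\end{Lem}

\begin{proof}
We first show $\sup_{\cC}A_g(w')\ge c\,w'(D)$. Cover $\tE$ by finitely many open sets, each containing the generic point of the centre of $w$, on which $D$ has an equation. One of these equations $f$ has $w'(f)=w'(D)$ and $w(f)\le0$. Write $f=s'/s$ with $s,s'\in W^0_{k_0}$ homogeneous, and put $i=\lfloor k/2k_0\rfloor$.

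Take homogeneous bases adapted to $w$ and $w'$. In $W^0_k$, replace each basis vector $b$ by a vector $b^\flat$ of the same weight that minimizes $w'$ subject to $w(b^\flat)\ge w(b)$. For $h$ in a homogeneous $w$-adapted basis of $W^0_{k-ik_0}$,
\[
w(s^ih)\ge w(s'^ih),\qquad w'(s^ih)=w'(s'^ih)-iw'(f).
\]
The $s'^ih$ are linearly independent in $\gr_wW^0_k$. Hence at least $\dim W^0_{k-ik_0}$ basis vectors satisfy $w'(b^\flat)\le w'(b)-iw'(f)$.

The normalized product therefore has $w$-value at least $A(w)-o(1)$ and $w'$-value at most $S(w')-c\max(w'(f),0)+o(1)$, with $c>0$ independent of $w'$. Since $\gr_wW^0$ is full, a small correction puts it in $\cC$. Now (S1) gives the assertion.

Choose an effective integral divisor $\Gamma$ with $D_g:=B_g+cD+\Gamma\ge0$ on $\tE$ for all members. The ideals $\mathfrak a_l=\sum_{g\in\cC}\cO(-\lceil lD_g\rceil)$ form a graded sequence, and we have shown that
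\[
\inf_{w'}\frac{A_{\tE}(w')+w'(\Gamma)}{w'(\mathfrak a_\bullet)}\ge1.
\]
By \cite[\S2]{JM}, this infimum is the limit of the corresponding infima for $\mathfrak a_l^{1/l}$. Each $\mathfrak a_l$ involves finitely many $g$, and $w'(\Gamma)\le CA_{\tE}(w')$. The lemma follows.
\end{proof}

Take $w$ trivial and $D=\operatorname{Supp}B_g$ for one member $g$. Since also $A_g\ge A_{\tE}-Cw'(D)$, we obtain finitely many members $g_i$ and $c'>0$ with
\begin{equation}\label{klt}
\max_iA_{g_i}\ge c'A_{\tE}.
\end{equation}

The next statement is a version for systems of \cite[Lemma 3.1]{LWX}. Its last step is inspired by the complements constructed in \cite{LXZ}.

\begin{Prop}\label{adj}
Let $\cW$ be semistable over $y$, and let $w$ be non-trivial and quasi-monomial with $\beta(w)=0$. Then $\gr_w\cW$ is a system, semistable over $y$. Its model $E'$ can be chosen so that residues of effective elements are effective.
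\end{Prop}

\begin{proof}
\emph{Step 1: the weight condition and {\rm(S1)}.}
Let $w'$ be a quasi-monomial valuation of $K'$, possibly trivial, and let $\xi\in\R^\rho_{\ge0}$. Choose coordinates $(u,u')$ in which $w$, $w'$ and $\omega$ are monomial. Let $w_\epsilon$ have weights $w+\epsilon\xi$ on $u$ and $\epsilon w'$ on $u'$. For a fixed $s$ with initial form $u^\alpha s'$ and for small $\epsilon$,
\[
w_\epsilon(s)=w(s)+\epsilon(\langle\xi,\alpha\rangle+w'(s')).
\]
This holds simultaneously for all monomials in a given finite set. Such monomials supply all but an arbitrarily small fraction of a basis of $W^j_k$ adapted to the composition $(w,w')$. The remaining basis vectors satisfy $w_\epsilon\ge w-C\epsilon k$.

Write $b_w\in\R^\rho$ for the new component of $\sum c_jb(\gr_wW^j)$, and use primes for the invariants of $\gr_w\cW$. We get
\[
S(w_\epsilon)\ge S(w)+\epsilon(\langle\xi,b_w\rangle+S'(w'))-o(\epsilon).
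\]
Since $A(w_\epsilon)$ is affine in $\epsilon$ and $\beta(w_\epsilon)\ge0=\beta(w)$,
\[
\langle\xi,\kappa_w-b_w\rangle+\beta'(w')\ge0 .
\]
For trivial $w'$ this gives $\kappa_w\ge b_w$. As $\langle w,\kappa_w-b_w\rangle=\beta(w)=0$, we have $\kappa_w=b_w$. Thus $\gr_w\cW$ is a system satisfying (S1).

\emph{Step 2: a general residue.}
The residues of effective elements of $K^\times\otimes\Q$ form a graded linear series $\mathfrak L_\bullet$ on $K'$ with linearly bounded poles. Being effective and having a residue are rational linear conditions on exponents. So the residue of any effective element is a convex combination of elements of $\mathfrak L_\bullet$.

By \eqref{klt} for $\gr_w\cW$, the sub-pair defined by some $\mathfrak L_l$ is klt. Its prime divisors of log discrepancy $\le1$ all appear on one smooth model. Only finitely many of them have $A'_g>1$ for some $g$ in $\mathfrak L_\bullet$, and after enlarging $l$ there are none.

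Let $g'$ be a normalized general element of a high power of $\mathfrak L_l$. Then $B_{g'}$ is sub-klt, and $A'_{g'}(P)\le1$ implies $A'_g(P)\le1$ for all $g$ in $\mathfrak L_\bullet$. It remains to find a $\Q$-factorial model on which $B_{g'}\ge0$.

\emph{Step 3: a log canonical lift.}
Lift $g'$ to an effective rational $g_1$. Take a log resolution $\tE$ of $B_{g_1}$ on which $w$ is monomial along $\Sigma=E_1\cap\dots\cap E_\rho$. The $E_i$ have coefficient one in $B_{g_1}$, and the other components meeting $\Sigma$ have coefficient less than one.

Suppose $A_{g_1}(w')<0$. Then the centre of $w'$ is not contained in $\Sigma$, so $w'(E_i)=0$ for some $i$. Moreover $w'(P)\ge cA_{\tE}(w')$ for some component $P$ of $B_{g_1}$ and a fixed $c>0$. Apply Lemma \ref{slack} to the finitely many divisors $P-qE_i$, with $q$ large. We get finitely many effective $g_2,g_3,\dots$ with $A_{g_i}(w)<0$ and $\max_{i\ge1}A_{g_i}\ge0$. Writing them as convex combinations, we may take them rational.

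A root $g$ of a general linear combination of high powers of $g_1,g_2,\dots$ is then effective and log canonical. Its residue is $g'$, up to a constant. On a dlt modification of $(E,B_g)$, the centre of $w$ is a stratum. It has codimension exactly $\rho$, since otherwise $B_{g'}$ would not be sub-klt. So its function field is $K'$, and $B_{g'}$ is the different, which is effective. Let $E'$ be a small $\Q$-factorialization of this stratum \cite{BCHM}.
\end{proof}

\subsubsection{Existence of minimizers}

\begin{Prop}\label{exist}
If $\cW$ is semistable over $y$ and $\inf\beta/A_E=0$, then $\beta(w)=0$ for a non-trivial quasi-monomial $w$ over $y$.
\end{Prop}

\begin{proof}
We follow the generic limit method of \cite{BJ}. Choose $w_i$ with $A_E(w_i)=1$ and $\beta(w_i)\to0$. Extend the ground field to an ultrapower $\Bbbk$ of $\Qb$. By Izumi's inequality, $w_\infty(f)=\lim w_i(f_i)$ is a real valuation of the extended function field.

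We claim $S(w_\infty)\ge\lim S(w_i)$. For the complete series of an ample line bundle on a smooth variety, \cite[Theorem 5.3]{BJ} states that $0\le S-\widetilde S_m\le CA/m$, where $A$ is the log discrepancy. Here $\widetilde S_m$ is obtained by integrating the volumes of the moving parts of the linear systems in the degree $m$ filtration, and it is always at most $S$. These volumes are constructible in families, so $\widetilde S_m$ commutes with the ultralimit. This proves the claim for such series.

Up to a fixed factor, each $W^j$ contains such a series of almost the same volume, on a model of the field generated by its ratios. The restrictions of the $w_i$ to that field have bounded log discrepancy, by the Jacobian formula. The claim follows.

Thus members of basis type have $w_\infty(B_g)\ge1-o(1)$, and $w_\infty$ is non-trivial. Choose $s,s'\in W^0_{k_0}$ of equal weight with $w_\infty(s')>w_\infty(s)$. Take an adapted basis containing a basis of $s^iW^0_{k-ik_0}$, where $i=\lfloor k/2k_0\rfloor$, and replace $s$ by $s'$. This gives a member $g_+$ with $w_\infty(B_{g_+})>1$.

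Let $\mathfrak a_l=\sum\cO_E(-\lceil lB_g\rceil)$, summed over the members with $w_\infty(B_g)\ge1$. Log canonical thresholds are constructible in families, so that of $\mathfrak a_l$ over $y$ is at most $1/l$. By \cite[Theorem 1.1]{Xu}, a finite threshold of a graded sequence on a klt variety is computed by a quasi-monomial valuation. We apply this at a generic point of the non-klt locus, made a closed point by enlarging the ground field. We obtain $w$ over $y$ with $A_E(w)\le w(\mathfrak a_\bullet)$.

Mixing members of basis type for $(w_\infty,w)$ with small powers of $g_+$ gives $w(\mathfrak a_\bullet)\le A_E(w)-\beta(w)$. Hence $\beta(w)\le0$.

Finally, spread out the log smooth model defining $w$ and specialize to a general $\Qb$-point. The valuation stays over $y$ and $A$ is unchanged. By upper semicontinuity of dimensions, $S$ does not decrease.
\end{proof}

\subsubsection{Bounded bases}

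\begin{Lem}\label{base}
For each $d\ge1$ there is $N_d$ such that, for every semistable system of dimension $d$ over a point, we may choose $E$ with a contraction $\pi\colon E\to Y$ and a very ample divisor $H$ on $Y$ satisfying
\[
\dim Y>0,\qquad h^0(Y,d(d+1)H)\le N_d .
\]
One can take $N_1=3$ and $N_2=28$.
\end{Lem}

\begin{proof}
Since $W^0$ is full, $-K_E$ is big, so $E$ is of Fano type. Passing to a terminalization preserves (S2). Run a $K$-MMP to a Mori fibre space. If its base is not a point, it is of Fano type, and we repeat the process on the base.

The base of an $\epsilon$-lc Mori fibre space of dimension $\le d$ is $\delta(d,\epsilon)$-lc \cite[Corollary 1.2]{Bi2}. So the last positive-dimensional variety $Y$ is a $\delta_d$-lc Fano variety, and such varieties are bounded \cite[Theorem 1.1]{Bi1}. As $E$ is a Mori dream space \cite{BCHM}, the rational contraction $E\dashrightarrow Y$ is a morphism on a small $\Q$-factorial modification \cite{HK}. For $d\le2$, $Y$ is $\PP^1$ or $\PP^2$.
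\end{proof}

\subsection{Non-archimedean analogue of $L^2$-extension}\label{na.sec}

\begin{Notation}[Non-archimedean setup]\label{not.na}
Let $E$ be a $\Q$-factorial projective model of $K$, $\pi\colon E\to Y$ a contraction, and $H$ very ample on $Y$ (with $H=0$ if $Y$ is a point). Let $G$ be very ample on a resolution $\tE$ of $E$. These data and $\omega$ are defined over $F$. We omit pull-backs from the notation. Extend a finite place $v$ to $\Qb$, with decomposition group $\mathfrak G_v$.
\end{Notation}

For $p\ge0$ put $r=\binom{p+d}d$ and $e=\binom{p+d}{d+1}$. Given a transcendence basis $x$ of $K$, set
\[
\Wr_p(f_1,\dots,f_r)=\det(\partial_x^\alpha f_i/\alpha!)_{|\alpha|\le p,\,i}\;(dx_1\wedge\dots\wedge dx_d)^{\otimes e}.
\]
This is independent of $x$, and $\Wr_p(gf_1,\dots,gf_r)=g^r\Wr_p(f_1,\dots,f_r)$.

\begin{Def}
A \emph{gauge} is an absolute value $|\cdot|$ on $K$ extending $|\cdot|_v$, together with a number $\lambda>0$, such that:
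\begin{enumerate}
\item[(G1)] every derivation of $K$ is a bounded operator;
\item[(G2)] if $f_{p,1},\dots,f_{p,r}$ are monomials of degree $O(p)$ in a fixed finite subset of $K^\times$, given for all large $p$, then
\[
\liminf_{p\to\infty}\Bigl(\frac{|\Wr_p(f_{p,1},\dots,f_{p,r})/\omega^e|}{\prod_i|f_{p,i}|}\Bigr)^{1/e}\le\frac1\lambda .
\]
\end{enumerate}
We put $\|f\|=\max_{\sigma\in\mathfrak G_v}|\sigma f|$.
\end{Def}

One should think of $\lambda$ as a lower bound for Temkin's norm of $\omega$ \cite{Te}. For $d=0$, (G2) says $\lambda\le|\omega|_v$.

A geometrically integral, generically smooth component of a special fibre defines an absolute value satisfying (G1). Divided derivatives in \'etale coordinates $x$ preserve its valuation ring, so
\begin{equation}\label{wr}
|\Wr_p(f_1,\dots,f_r)/(dx)^e|\le\textstyle\prod|f_i| .
\end{equation}
Hence, for almost all $v$, good reduction gives a \emph{standard} gauge with $\lambda=1$.

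Fix a gauge, a point $x\in\tE(\Qb)$ with image $y\in Y$, and local generators of $H$ and $G$ at $x$. If $y\notin H$, we use the generator $1$ for $H$. For rational $\epsilon>0$ put
\[
\varphi_\epsilon(x)=\sup\Bigl\{\frac1k\log\frac{|f(x)|}{\|f\|}\ \Big|\ 0\ne f\in H^0(\tE,k(H+\epsilon G))\Bigr\},\qquad\varphi_*(x)=\limsup_{\epsilon\to0}\varphi_\epsilon(x).
\]

\begin{Lem}\label{cauchy}
The number $\varphi_\epsilon(x)$ is finite. Suppose that $y\notin H$, that $\nu$ is monomial with centre $y$ on $Y$, and that $0\ne f\in H^0(E,D)$. Then there is an integer $C$, independent of $k$ and $q$, such that every $\tilde f\in H^0(E,kqH+kD)$ with the same initial form as $f^k$ satisfies
\[
\|\tilde f\|\ge C^{-k}\exp(-kq\,\varphi_{C/q}(x)).
\]
\end{Lem}

\begin{proof}
Let $x_1,x_2$ be points on a smooth projective curve with a fixed line bundle. The value at $x_1$ of a section of its $k$-th power is at most $C^k$ times the largest of the first $Ck$ Taylor coefficients at $x_2$. To see this, multiply by the $k$-th power of a fixed rational section to get a function with poles only at $x_2$. Such functions have a basis of monomials in finitely many generators, with distinct pole orders. After rescaling the local parameter, the generators may be taken monic with integral Laurent expansions. The estimate follows by solving a triangular system.

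The gauge defines a point of $\tE$ over a larger valued field. By (G1), the Taylor coefficients of $f$ of order $j$ at this point are at most $C^j|f|$. Joining this point to $x$ by a curve shows $\varphi_\epsilon(x)<\infty$.

At a fixed general point of $\Sigma$, one Taylor coefficient of $\tilde f$ of order $O(k)$ is the $k$-th power of a fixed non-zero number. Let $x_1\in\tE$ be the image of that point. Coefficients of algebraic power series grow at most geometrically. So some Taylor coefficient of $\tilde f$ at $x_1$, of order $O(k)$, is at least $C^{-k}$.

Apply the corresponding divided derivative and clear the new poles by the $k$-th power of a fixed function. By (G1), we obtain $f_1\in H^0(\tE,kqH+CkG)$ with $\|f_1\|\le C^k\|\tilde f\|$ and $|f_1(x_1)|\ge C^{-k}$.

Join $x_1$ to $x$ by a chain of curves in the connected fibre over $y$, on which $H$ is trivial. By the first paragraph, $f_1$ has a Taylor coefficient of order $O(k)$ and size at least $C^{-k}$ at the next point of the chain. Differentiate again and repeat until $x$ is reached. No constant depends on $q$.
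\end{proof}

\begin{Prop}\label{na}
Let $y\notin H$, let $\nu$ be monomial with centre $y$ on $Y$, and let $\eta>0$. There is a gauge $(|\cdot|',\lambda')$ for $(K',\omega')$ such that
\[
|g'|'/\lambda'\le e^{t(\varphi_*(x)+\eta)}\,\|g\|/\lambda
\]
whenever $t\ge0$, $g\in K^\times\otimes\R$ has residue $g'$, and $B_g+tH\ge0$ on $E$. For almost all $v$, this holds for the two standard gauges with $\varphi_*(x)=\eta=0$.
\end{Prop}

\begin{proof}
Where all the data have good reduction, integral sections have integral initial forms. This proves the last assertion.

In general, let $\Lambda$ be the free group on $\dv\omega$, $H$ and an ample divisor of $E$. Put $R=\bigoplus_{D\in\Lambda}H^0(E,D)$. Give $\overline R=\gr_\nu R$ the quotient norms on homogeneous pieces and their maximum on sums. Let $U\in\overline R$ be the function $1$ in degree $H$.

Choose generators of the tangent sheaf of an affine open subset of $\Sigma$ on which all initial coefficients are regular. After clearing poles, they lift to homogeneous derivations of $R$, bounded by (G1). These induce bounded derivations $\partial_i$ of $\overline R$. Choose a homogeneous $\gamma\in\overline R$ such that
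\[
\overline R[1/\gamma]=\cO(\Sigma^\circ)[\Lambda\oplus\Z^\rho]
\]
for a smooth affine open $\Sigma^\circ\subset\Sigma$, and such that the $\partial_i$ generate its tangent sheaf up to units.

Let $\cS_0$ be the compact set of bounded multiplicative seminorms on $\overline R$. The spectral radius is $\varrho(f)=\max_{\cS_0}|f|$. Enumerate the non-zero homogeneous elements as $\gamma_1=U^q\gamma,\gamma_2,\dots$. Let $\cS_i\subset\cS_{i-1}$ be the set where $|\gamma_i|$ is maximal, and choose $|\cdot|'\in\bigcap\cS_i$. By Lemma \ref{cauchy},
\[
|U|'^q|\gamma|'=\varrho(U^q\gamma)\ge C^{-1}e^{-q\varphi_{C/q}(x)} .
\]
Since $|\gamma|'\le\varrho(\gamma)$, a large $q$ gives $|\gamma|'>0$ and $|U|'\ge e^{-\varphi_*(x)-\eta}$.

For small $\tau>0$, the formula $f\mapsto\sup_j\tau^j|\partial_i^jf/j!|'$ defines a point of $\cS_0$ that dominates $|\cdot|'$. By induction it lies in every $\cS_l$, so it agrees with $|\cdot|'$ on homogeneous elements. Thus $|\partial_if|'\le\tau^{-1}|f|'$ for these. The kernel of $|\cdot|'$ on $\cO(\Sigma^\circ)$ is therefore a proper ideal stable under all derivations, hence zero. We get an absolute value on $K'$ satisfying (G1).

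Let $\vartheta$ be $u^{-\kappa_\nu}$ placed in degree $\dv\omega$, and put $\lambda'=\lambda|\vartheta|'$. For rational $g$ and $t$, a power $g^l$ lies in degree $l(tH-\dv\omega)$ and has initial form $(g'\vartheta^{-1}U^t)^l$. This gives the stated inequality. The real case follows by approximation, since the hypotheses are rational linear conditions.

It remains to prove (G2). Suppose that monomials $f_{p,i}$ in a finite set $\Phi\subset K'^\times$ make the quantity in (G2) at least $\theta/\lambda'$ for all large $p$, where $\theta>1$. For the remaining $p$, enlarge $\Phi$ and choose monomials with non-zero Wronskian.

Write the elements of $\Phi\cup\{u_1,\dots,u_\rho\}$ as $a_j/a_0$, with $a_j\in\overline R$ homogeneous of one $\Lambda$-degree $D$. Fix $\epsilon>0$. By compactness, after multiplying all $a_j$ by a monomial in the $\gamma_i$ with rapidly decreasing exponents, we have $\varrho(a_j)\le e^\epsilon|a_j|'$ for all $j$.

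For an integer $C$ independent of $\epsilon$, the $r$ elements
\[
a_0^{Cp}\,u^\alpha f_{p-|\alpha|,i}\qquad(|\alpha|\le p)
\]
are monomials of degree $Cp$ in the $a_j$. Lift them to $\tilde f_1,\dots,\tilde f_r\in H^0(E,CpD)$, using products of fixed lifts of the $a_j$ and of fixed high powers of the $a_j$. For large $p$, each $\|\tilde f_i\|$ is then at most $e^{2\epsilon Cp}$ times the value $|\cdot|'$ of its initial form.

The Wronskian matrix of the initial forms is block triangular with respect to $\alpha$. Hence $\Wr_p(\tilde f)/\omega^e\in H^0(E,rCpD+e\dv\omega)$ has initial form
\[
\pm\,\vartheta^e\prod_i\operatorname{in}(\tilde f_i)\prod_{|\alpha|\le p}\frac{\Wr_{p-|\alpha|}(f_{p-|\alpha|,\bullet})}{\omega'^{\,e_\alpha}\prod_if_{p-|\alpha|,i}},\qquad\text{where }\sum e_\alpha=e .
\]
As $pr=(d+1)e$, we get
\[
\liminf_p\Bigl(\|\Wr_p(\tilde f)/\omega^e\|\Big/\prod\|\tilde f_i\|\Bigr)^{1/e}\ge\theta e^{-2\epsilon C(d+1)}/\lambda .
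\]
For each $p$, conjugate the $\tilde f_i$ by an element of $\mathfrak G_v$ so that the numerator is attained by $|\cdot|$. They remain monomials in a fixed finite set. For small $\epsilon$ this contradicts (G2) on $K$.
\end{proof}

\subsection{Arakelov theory of systems}\label{norm.sec}

We take $F$ totally imaginary. A \emph{normed series} is defined over $F$ and has submultiplicative norms on its homogeneous pieces. At finite places they are ultrametric, $\mathfrak G_v$-invariant norms over $\Qb$, given on each piece by a fixed basis for almost all $v$. At infinite places they are norms over $\C$.

The degree $\dg$ of a piece is defined by the determinant norms $\inf\prod\|e_i\|$, and $\dg W_k$ is the sum over the pieces. Degrees do not change when $F$ is enlarged and the local data are transported by Galois conjugation. They are superadditive in exact sequences, and additive along filtrations up to $O(\dim\cdot\log\dim)$. So the \emph{slope}
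\[
\mu(W)=\liminf_k\frac{\dg W_k}{k\dim W_k}
\]
is unchanged on passing to $\gr_\nu W$ with quotient norms.

For a system of normed series and $v\mid\infty$, put $T=\operatorname{Hom}(M,\C^\times)$, $\Omega=z^\kappa\omega\wedge\dlog z$, and
\[
\psi_v=\sum_jc_j\sup\Bigl\{\frac1k\log\frac{|s|^2}{\|s\|_v^2}\ \Big|\ 0\ne s\in W^j_k\otimes\C\text{ homogeneous}\Bigr\}.
\]
This function on $E_v(\C)\times T$ is an increasing limit of \emph{finite-level weights}, in which each supremum is taken over a finite set.

\begin{Def}
A \emph{normed system} is a system of normed series, with gauges at the finite places, almost all standard, such that:
\begin{enumerate}
\item[(N1)] $\|g\|_v\le\lambda_v\prod\|s_i\|_v^{e_i}$ for every finite $v$ and every member $gz^\kappa=\prod s_i^{e_i}$;
\item[(N2)] $\int e^{-\psi_v}|\Omega|^2\ge1$ for every infinite $v$.
\end{enumerate}
Its slope is $\mu(\cW)=\sum c_j\mu(W^j)$.
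\end{Def}

We need Zhang's inequality \cite{Zh} for norms that may not come from continuous metrics. Let $R$ be the normed section ring of an ample line bundle. For a subvariety $Z$, let $R|_Z$ be its restriction with the quotient norms. Put $h(x)=\mu(R|_x)$.

\begin{Lem}\label{zhang}
For every subvariety $Z$ we have $\mu(R|_Z)\ge h_{\min}:=\inf_xh(x)>-\infty$.
\end{Lem}

\begin{proof}
Finite generation bounds all these slopes from below. We use induction on $p=\dim Z$. Let $p>0$, $r_k=\dim(R|_Z)_k$, $\chi_k=\dg(R|_Z)_k$ and $a<\mu(R|_Z)$.

By the absolute Siegel lemma \cite[Theorem 5.2]{Zh}, there is a non-zero $s\in(R|_Z)_{k_0}$ over $\Qb$ with $\dg s\ge k_0a$. In large degrees, $(R|_Z)/(s)$ has a finite filtration by shifts of rings $R|_{Z_i}$ with $\dim Z_i<p$, each generated by a fixed element. By induction,
\[
\chi_k\ge\chi_{k-k_0}+k_0a\,r_{k-k_0}+k(h_{\min}-o(1))(r_k-r_{k-k_0}).
\]
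Summing over $k$ gives $(p+1)\mu(R|_Z)\ge a+p\,h_{\min}$. Let $a\to\mu(R|_Z)$.
\end{proof}

\begin{Lem}\label{push}
Let $\cW$ be semistable. For each finite-level weight $\psi$, either $\int_Te^{-\psi}|\Omega|^2=\infty$, or there are $c>0$ and finitely many members $g_i$ over $\C$ with
\[
\int_Te^{-\psi}|\Omega|^2\ge c\,|\omega|^2/\max|g_i|^2 .
\]
Moreover, $\int e^{-\psi}|\Omega|^2<\infty$ for some finite-level weight.
\end{Lem}

\begin{proof}
The function $\psi-\log|z^\kappa|^2$ is uniformly Lipschitz in $\log|z|$. By linear programming duality, its infimum over $T$ is either $-\infty$ or $\max\log|g_i|^2+O(1)$. Here the $g_i$ are the vertices of the polytope of members formed from the chosen sections. This proves the first assertion.

For the second, take the members in \eqref{klt}. Mix them with a small power of finitely many products whose weights surround $\kappa$. The resulting integrand decays exponentially in $\log|z|$ and is still integrable on $\tE$.
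\end{proof}

The next proposition is a form of Berndtsson's convexity \cite{Be}, proved by the method of Guan and Zhou. We use their theorem \cite[Theorem 2.2]{GZ} in this form: on a Stein manifold submersive over a disc, with a plurisubharmonic weight, an $L^2$ holomorphic top form on the central fibre extends to a relative form whose mean squared fibre norm is at most its own.

\begin{Prop}\label{ot}
Let $\nu$ be monomial with centre $y\notin H$ on $Y$. Let $\psi$ be a finite-level weight, and let $\psi'$ be obtained by replacing its sections by their initial forms. Let $\phi$ be continuous and plurisubharmonic on $Y\setminus H$. Suppose that every holomorphic $f$ on a Zariski open subset of $E$ with $I(f):=\int|f|^2e^{-\psi-\phi}|\Omega|^2<\infty$ lies in $H^0(Y,mH)$. Then some $f\in H^0(Y,mH)$ satisfies
\[
f(y)=1,\qquad I(f)\le I':=e^{-\phi(y)}\int e^{-\psi'}|\Omega'|^2 .
\]
\end{Prop}

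\begin{proof}
We may assume $I'<\infty$. After toroidal blow-ups, choose a smooth affine open set $E^\circ$ meeting $\Sigma$ and disjoint from $H$, on which the sections and $\omega$ are monomials in $u$ times units. Consider the family over the $\tau$-line
\[
\{(x,\tilde u,\tau)\in E^\circ\times(\C^\times)^\rho\times\C\mid u(x)=\tau\tilde u\}\times T .
\]
Replacing $u$ by $\tilde u$ in the monomials gives a plurisubharmonic weight $\psi_\tau$ and a relative form $\Omega_\tau$. They equal $(\psi,\Omega)$ at $\tau=1$ and $(\psi',\Omega')$ at $\tau=0$.

For $\tau\ne0$ the corresponding integrals $I_\tau$ are comparable to $I$. Put $J(\tau)=\min\{I_\tau(f)\mid f(y)=1\}$. It depends only on $|\tau|$.

Extend $\Omega'$ over the unit disc as $f\,\Omega_\tau$. Average $f$ over the compact torus of $T$ and over $(\tilde u,\tau)\mapsto(e^{-i\theta}\tilde u,e^{i\theta}\tau)$. Then $f$ depends only on $x$, so it lies in $H^0(Y,mH)$ and $f(y)=1$. Thus $J$ is finite, and its mean over the disc is at most $I'$.

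Extension over discs not containing $0$, with Jensen's inequality, shows that $\log J$ is superharmonic. It is therefore concave in $\log|\tau|$. It is bounded below as $\tau\to0$, by the sub-mean inequality on the tori $|\tilde u_i|\approx1$, because $f=1$ on $\Sigma$. Hence $J$ is non-increasing in $|\tau|$, and $J(1)\le I'$.
\end{proof}

\begin{Lem}\label{santalo}
Let $\cW$ be a normed system with $d=0$ and $M=\Z^n$. Put $\vol=\lim k^{-n}\dim W^0_k$. Then
\[
\mu(\cW)\le\frac12\log\frac{(2\pi^2)^n}{c_0^n\vol}.
\]
\end{Lem}

\begin{proof}
Here $\omega\in F^\times$, and each $W^j_k$ has a basis of monomials $z^a$. The points $a/k$ equidistribute in a convex body $Q_j$ with barycentre $b_j$. For $v\mid\infty$, let $C_{j,v}$ be the concave envelope of the values $-\frac1k\log\|z^a\|_v$ at $a/k$. Define $C_{j,\mathrm f}$ in the same way from the weighted sum over the finite places. Writing a bar for the mean over $Q_j$,
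\[
\mu(W^j)\le\overline C_{j,\mathrm f}+\sum_{v\mid\infty}n_v\overline C_{j,v}.
\]
By concavity, (N1) and $\lambda_v\le|\omega|_v$,
\[
\sum_jc_j\overline C_{j,\mathrm f}\le\sum_jc_jC_{j,\mathrm f}(b_j)\le\sum_{v\nmid\infty}n_v\log|\omega|_v .
\]

For $v\mid\infty$, regard $\Psi=\psi_v-\log|z^\kappa|^2$ as a convex function of $\log|z|^2\in\R^n$. Condition (N2) says $\pi^n|\omega|_v^2\int e^{-\Psi}\ge1$. The functional Santal\'o inequality \cite{AKM} gives $\xi\in\R^n$ with
\[
\int e^{-\Psi}\int e^{-\Psi^*(\alpha)+\langle\xi,\alpha\rangle}d\alpha\le(2\pi)^n,
\]
where $\Psi^*$ is the Legendre transform. For $\alpha$ in the interior of $Q_0$,
\[
-\Psi^*(c_0(\alpha-b_0))\ge2c_0C_{0,v}(\alpha)+2\sum_{j>0}c_jC_{j,v}(b_j).
\]
Apply Jensen's inequality on $c_0(Q_0-b_0)$, whose barycentre is $0$. We get
\[
\sum_jc_j\overline C_{j,v}\le\frac12\log\frac{(2\pi^2)^n}{c_0^n\vol}+\log|\omega|_v .
\]
The product formula for $\omega$ finishes the proof.
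\end{proof}

\section{Main theorem and the proof}

Let $N_i$ be as in Lemma \ref{base} and put $C(d)=\frac12\sum_{i=1}^d\log N_i$. Thus $C(0)=0$, $C(1)=\frac12\log3$ and $C(2)=\frac12\log84$.

\begin{Thm}[Main theorem]\label{main}
Let $(X,\Delta)$ be as in Notation \ref{not.ar} and K-semistable. Suppose that a torus of dimension $n-d\ge0$ acts faithfully on $(X,\Delta)_{\Qb}$. Then every metrized model satisfies
\[
\hh(\cX,\overline\cL)\le\frac12\log\frac{(2\pi^2)^n\,n!}{V}+C(d).
\]
\end{Thm}

\begin{Rem}
The bound does not depend on $F$. For a K-semistable Fano manifold, it therefore bounds from below the infimum of $h_K$ over all models and all finite extensions, which is Odaka's modular height. No minimizing model needs to exist.
\end{Rem}

\begin{Ex}
The constant $C(d)$ applies, in every dimension, to the K-semistable pairs among toric bundles over a $d$-dimensional base and iterated cones over a $d$-dimensional pair. The constant $C(1)$ applies to all K-semistable $T$-varieties of complexity one.
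\end{Ex}

\begin{proof}[Proof of Theorem \ref{main}]
We reduce the dimension of a normed system to zero through two claims. The sum of the dimension and the rank of $M$ is $n$ throughout, and the growth of $W^0$ is always $V/n!$.

\begin{claim}\label{c1}
There is a semistable normed system of dimension $d$ with $c_0=1$ and slope $\hh(\cX,\overline\cL)$.
\end{claim}

\begin{proof}
Give the series of Example \ref{ex.top} the norms of the lattices $H^0(\cX,k\cL)$ and the sup norms. By the arithmetic Hilbert--Samuel theorem \cite{Zh}, its slope is $(\overline\cL^{\,n+1})/((n+1)V[F:\Q])$.

For each $\mathfrak p$, choose a component $\Gamma$ of $\cX_{\mathfrak p}$ that computes $a_{\mathfrak p}$. Let $\lambda$ be the absolute value of $\omega$ along $\Gamma$, as a section of the dualizing sheaf. By the reduced fibre theorem \cite{BLR}, after a finite extension the normalized model has a geometrically integral, generically smooth component over $\Gamma$. The dualizing sheaf of the normalization is contained in the pull-back of the original one. So \'etale coordinates $x$ satisfy $|dx/\omega|\le1/\lambda$, and \eqref{wr} gives a gauge. It is standard for almost all $\mathfrak p$.

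Since $\cL=\Theta-K_{\cX/\cO_F}-\mathcal D$, an integral section $f$ of $k\cL$ satisfies $|f|\le(\lambda|\varpi|^{-a_{\mathfrak p}})^k$, where $\varpi$ is a uniformizer. At an infinite place, $\int e^{-\psi_v}|\omega|^2\ge\mu_v(X_v(\C))$. Rescaling the norms at finitely many places gives (N1) and (N2), and the slope becomes $\hh(\cX,\overline\cL)$.

If $d<n$, a generic real one-parameter subgroup of the torus defines a quasi-monomial valuation $w$ of rational rank $n-d$. Its invariant $\beta(w)$ is a Futaki invariant, hence zero. By Proposition \ref{adj}, $\gr_w\cW$ is semistable of dimension $d$. Give it the quotient norms.

Proposition \ref{na}, with $Y$ a point and $t=0$, gives (N1). By Lemma \ref{push}, square-integrable holomorphic functions are constant. So Proposition \ref{ot} shows that every finite-level weight of $\gr_w\cW$ has integral at least one. One of these integrals is finite, and dominated convergence gives (N2).
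\end{proof}

\begin{claim}\label{c2}
Let $\cW$ be a semistable normed system of any dimension $d\ge1$, and let $\eta>0$. There is a semistable normed system $\cW'$ of smaller dimension with
\[
c_0'\ge(1-\eta)c_0,\qquad\mu(\cW')\ge\mu(\cW)-\tfrac12\log N_d-O_d(\eta).
\]
\end{claim}

\begin{proof}
Take $\pi\colon E\to Y$ and $H$ from Lemma \ref{base}. Put $m=d(d+1)$ and $N=h^0(Y,mH)\le N_d$.

\emph{Step 1: a small perturbation.}
On a resolution $\tE$, choose linearly equivalent, effective, very ample divisors $G_0,\dots,G_d$ with empty intersection. As $E$ is of Fano type, there are $\theta>0$ and $g_0\in K^\times\otimes\Q$ such that $B_{g_0}$ is klt and $B_{g_0}\ge\theta\sum G_i$ on $E$. Enlarge $F$ so that all these data are defined over it. Let $\chi_i$ be the functions representing one Fubini--Study metric on the divisors $G_i$, and put $\chi=\max(0,\chi_0,\dots,\chi_d)$.

For small $\delta\in(0,\eta)$, multiply all $c_j$ by $1-\delta$ and add the series generated by $g_0z^\kappa$ with coefficient $\delta$. Give $g_0z^\kappa$ the norm $|g_0|_v/\lambda_v$ at finite places and $1$ at infinite places. The resulting system $\cW_\delta$ is semistable and satisfies (N1). Its members have $B_g\ge\delta\theta\sum G_i$ on $E$.

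We fix $\delta$ so small that $\mu(\cW_\delta)\ge\mu(\cW)-\eta$ and, by Fatou's lemma, each measure $e^{-\psi_{\delta,v}-\delta\theta\chi}|\Omega|^2$ has mass at least $e^{-\eta}$. Choose a measure $\sigma_v$ of mass $e^{-\eta}$ dominated by it.

By \cite{BLY}, a finite measure on projective space that charges no hyperplane can be balanced. So $H^0(Y_v,mH)$ has a basis $f_1,\dots,f_N$ with
\[
\int f_i\bar f_j\,e^{-m\phi_v}d\sigma_v=\frac{e^{-\eta}}N\delta_{ij},\qquad\text{where }m\phi_v=\log\sum|f_i|^2 .
\]
By the Cauchy--Schwarz inequality, for every $f\in H^0(Y_v,mH)$ and every $y$,
\begin{equation}\label{berg}
\int|f|^2e^{-m\phi_v}d\sigma_v\ge\frac{e^{-\eta}}N\,|f(y)|^2e^{-m\phi_v(y)} .
\end{equation}

\emph{Step 2: a point of small height.}
For a small rational $\epsilon\le\delta\theta/m$, let $R^i$ be the section ring of $H+\epsilon G_i$ on $\tE$. Use the gauge norms $\|\cdot\|_v$ at finite places and the sup norms of $\phi_v+\epsilon\chi_i$ at infinite places. The height function $h$ of $R^0$ is finite by Lemma \ref{cauchy}. Choose $x$ with $h(x)\le\inf h+\eta$, and let $y\in Y$ be its image.

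Replace $H$ by a linearly equivalent divisor over $F$ that avoids $y$. Multiplication by an $F$-rational function scales $\|\cdot\|_v$ by a constant, so this shifts all heights and slopes equally. For the same reason, the slopes for $R^i$ and $R^0$ differ by $O(\epsilon)$. Summing over the places of a field of definition of $x$, put
\[
h_*=\sum_{v\nmid\infty}n_v\varphi_{*,v}(x)+\frac12\sum_{v\mid\infty}n_v\phi_v(y).
\]
Multiplying sections by powers of a fixed basis of $H^0(G_0)$ shows $h(x)\ge h_*+\epsilon h_{G_0}(x)$. Here $h_{G_0}$ is a fixed Weil height, bounded below. So for small $\epsilon$, Lemma \ref{zhang} gives
\begin{equation}\label{low}
\mu(R^i|_Z)\ge h_*-2\eta\qquad\text{for all }i\text{ and all }Z\subset\tE .
\end{equation}

\emph{Step 3: degeneration towards $y$.}
Regard $\cW_\delta$ as semistable over $y$. We inductively construct a monomial valuation $\nu$ and a system $\cW'$, semistable over $y$ with model $E'$. The system $\cW'$ consists of $\gr_\nu\cW_\delta$ and some added series. We start with the trivial valuation.

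Suppose that the centre of $\nu$ on $Y$, which contains $y$, is not $y$. Choose $s\in H^0(Y,H)$ vanishing at $y$ but not on this centre. Then $s$ vanishes along a prime divisor $P$ of $E'$. Choose $G_i$ not containing the centre of $P$ on $\tE$. Let $Z$ be the centre of $\nu$ on $\tE$, and consider the series $W=R^i|_Z$, of weight zero.

Members are effective on $E'$, so $\beta'(\ord_P)\le1$. On the other hand, $\ord_P\ge0$ on $W$ and $\ord_P(s^k)\ge k$. The concave transform of $\ord_P$ is thus non-negative with supremum at least one, on a body of dimension at most $d$. Hence $S(W;\ord_P)\ge1/(d+1)$.

Add $W$ to $\cW'$ with the largest coefficient that preserves (S1). This coefficient is at most $d+1$, and by maximality $\inf\beta'/A_{E'}=0$. Each round lowers the dimension, so there are at most $d$ rounds and the total added coefficient $t$ is at most $m$.

Every member of the enlarged system is the residue of a product $g$ of a member of $\cW_\delta$ and elements of the $R^i$ of total degree $t$. Since $\epsilon t\le\delta\theta$,
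\begin{equation}\label{eff}
B_g+tH\ge0\quad\text{on }E .
\end{equation}
As $y\notin H$, the last assertion of Proposition \ref{adj} shows that (S2) persists. Propositions \ref{exist} and \ref{adj} now give a semistable degeneration along a non-trivial valuation, which we compose with $\nu$.

We stop when $\nu$ has centre $y$ on $Y$. Then $\cW'$ is semistable over a point and has dimension less than $d$. Enlarge $F$ so that $\cW'$ is defined over it, and use the quotient norms. By \eqref{low},
\begin{equation}\label{gain}
\mu(\cW')\ge\mu(\cW)+t\,h_*-O_d(\eta).
\end{equation}

\emph{Step 4: restoring {\rm(N1)} and {\rm(N2)}.}
At a finite place, the products $g$ above satisfy $\|g\|_v\le\lambda_v\prod\|s_i\|_v^{e_i}$. By \eqref{eff} and Proposition \ref{na}, there is a gauge for which $\cW'$ satisfies (N1) up to the factor $e^{t(\varphi_{*,v}(x)+\eta_v)}$. For almost all $v$, the gauge is standard and this factor is $1$. We may take $\sum n_v\eta_v\le\eta$.

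At an infinite place, let $\psi'$ be a finite-level weight of $\cW'$. Lift its sections isometrically to get a weight $\psi$. Then
\[
\psi+(m-t)\phi_v\le\psi_0+\delta\theta\chi+m\phi_v
\]
for a finite-level weight $\psi_0\le\psi_{\delta,v}$ of $\cW_\delta$.

Recall that members of $\cW_\delta$ have $B_g\ge\delta\theta\sum G_i$. So by Lemma \ref{push}, a holomorphic function that is square-integrable for the left side has poles bounded by $mH$ on $E$. It therefore lies in $H^0(Y,mH)$. Proposition \ref{ot} with $\phi=(m-t)\phi_v$, together with \eqref{berg}, gives
\[
\int e^{-\psi'}|\Omega'|^2\ge e^{-\eta}N^{-1}e^{-t\phi_v(y)} .
\]
By Lemma \ref{push} and dominated convergence, the same holds for the full weight of $\cW'$.

Multiplying the norms of the full series in degree $k$ by $e^{ka_v/c_0'}$ lowers the slope by $\sum n_va_v$. We take
\[
a_v=t(\varphi_{*,v}(x)+\eta_v)\quad(v\nmid\infty),\qquad a_v=\tfrac12(\eta+\log N+t\phi_v(y))\quad(v\mid\infty).
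\]
This restores (N1) and (N2), at a cost of at most $t\,h_*+\frac12\log N+O_d(\eta)$. The term $t\,h_*$ cancels against \eqref{gain}, which proves the claim.
\end{proof}

Start from Claim \ref{c1} and apply Claim \ref{c2} until the dimension is zero. Each of $N_1,\dots,N_d$ is used at most once. Lemma \ref{santalo} then gives
\[
\hh(\cX,\overline\cL)-C(d)-O_d(\eta)\le\frac12\log\frac{(2\pi^2)^n\,n!}{(1-\eta)^{nd}\,V}.
\]
Letting $\eta\to0$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\hh_n>0$ be the normalized height of $\PP^n_\Z$ with the Fubini--Study metric. The conjecture reads $V\hh\le(n+1)^n\hh_n$. By Theorem \ref{main},
\[
V\hh\le f_d(V):=V\Bigl(\frac12\log\frac{(2\pi^2)^nn!}V+C(d)\Bigr).
\]
Since $f_n(V)\to0$ as $V\to0$, we get (1). K-semistable Fano varieties with $V\ge V_n$ are bounded \cite{Ji}.

For (2), suppose first that $X_{\Qb}\not\cong\PP^n$. If $X$ is smooth, then $V\le2n^n$ by \cite{LM}. A singular klt point has normalized volume at most $2(n-1)^n$ \cite{OA}. So in the singular case Liu's inequality \cite{Liu} gives $V\le(1+\frac1n)^n\,2(n-1)^n<2n^n$.

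The function $f_d$ is increasing on $(0,2n^n]$. With $\gamma$ denoting Euler's constant, Stirling's formula gives
\[
\lim_{n\to\infty}\frac{f_d(2n^n)}{(n+1)^n\,\hh_n}=\frac2e\cdot\frac{\log(2\pi^2)-1}{\gamma+\log\pi}<0.85 .
\]
This proves the inequality for $n\ge n_0(d)$.

Finally, let $X=\PP^n$ after extending $F$. Take $\omega=dx_1\wedge\dots\wedge dx_n$ and the rescaled norms from the proof of Claim \ref{c1}. Then $W^0_k$ consists of the polynomials of degree at most $p=k(n+1)$. We have $e=kr$, and the monomials have Wronskian $\pm\omega^e$. By \eqref{wr} and (N1), their determinant has norm at least one at every finite place. Hence $\hh(\cX,\overline\cL)$ is at most the normalized height of the standard model with the same metrics. That height is largest for the Fubini--Study metric, since K\"ahler--Einstein metrics minimize the Ding functional \cite{Be}.
\end{proof}

\end{document}
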